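# Tracy–Widom laws for the largest eigenvalue of log-concave random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the largest eigenvalues of a real symmetric or complex Hermitian random matrix of size $N$ obey the Tracy–Widom laws, with a polynomial rate, under two hypotheses. The Hessian of the log-density is comparable to that of the Gaussian ensembles, and the law is invariant under conjugation by some irreducible group, which may be finite. We require no independence, no decay of correlations and no invariance under the full orthogonal or unitary group, and we assume nothing about the density of states. The main step is a Poincaré inequality weighted by two resolvents, obtained by conditioning the matrix on two Gaussian probe vectors. It excludes outliers, forces a square root edge, and gives eigenstate thermalization down to the scale $N^{-2/3+\omega}$.

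## 1. Introduction and main results

The subject of this paper is edge universality for random matrices in which every entry may depend on every other. Let $H$ be a real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$) random matrix of size $N$ with largest eigenvalue $\lambda_1$. Edge universality means that, for suitable deterministic $E_N$ and $\gamma_N$,

$$\lim_{N\to\infty}\mathbb P\big(\gamma_NN^{2/3}(\lambda_1-E_N)\le r\big)=\mathrm{TW}_\beta(r),\qquad r\in\mathbb R,\tag{1.1}$$

where $\mathrm{TW}_\beta$ is the limit found by Tracy and Widom for the Gaussian ensembles.

This has been established along two separate lines. For Wigner matrices it was proved in [So, EYY, LY]. Bourgade [Bo] obtained the rate $N^{-2/9+\omega}$, and Schnelli and Xu [SX] the rate $N^{-1/3+\omega}$. For invariant ensembles it was proved in [DG, BEY, KRV]. Extensions cover entries with decaying correlations, under conditions on the solution of the Dyson equation [AC, AEKS]. They also cover sample covariance matrices with independent log-concave columns [BX, CL] and invariant several-matrix models with a small interaction [FG]. These results rest on exact or approximate independence, or on full invariance. For convex several-matrix models, the available proofs that there are no outliers use further structure of the potential; see [JNP] and its references.

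We show that neither independence nor full invariance is needed. Suppose that $H$ has density proportional to $\mathrm e^{-\beta N\Phi(H)/2}$, where $K^{-1}\le\nabla^2\Phi\le K$ and $\Phi$ is invariant under an irreducible group. Theorem 1.3 then gives

$$\sup_{r>r_0}\Big|\mathbb P\big(\gamma_NN^{2/3}(\lambda_1-E_N)\le r\big)-\mathrm{TW}_\beta(r)\Big|\le N^{-c}\tag{1.2}$$

for an absolute constant $c>0$. The function $\Phi$ is otherwise arbitrary and may change arbitrarily with $N$. Our exponent $c$ is small, so for Wigner matrices (1.2) does not improve on [SX].

In this generality there is no usable cumulant expansion, no closed equation for the resolvent and no explicit eigenvalue density. Integration by parts still gives loop equations, but they contain the force $\nabla\Phi(H)$, which need not commute with $H$. The central task is to show that this force acts on the edge eigenvectors almost as a deterministic scalar.

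To do so we take $z$ just above the spectrum and reveal the vectors $v=(z-H)^{-1}h$ and $v'=(z-H)^{-1}h'$, where $h,h'$ are Gaussian. Given these probes, $H$ is still log-concave. So for any Lipschitz matrix function $y$, the number $v^*y(H)v'$ is close to a function of $(v,v')$. The probes carry so little information about $H$ that this function must be close to $v^*ev'$ for a deterministic matrix $e$. Irreducibility makes $e$ a scalar.

### 1.1. Setup and main results

Let $\mathbb F=\mathbb R$ if $\beta=1$ and $\mathbb F=\mathbb C$ if $\beta=2$. Let $\mathcal H$ be the space of self-adjoint $N\times N$ matrices over $\mathbb F$. Gradients and Lipschitz constants refer to the Hilbert–Schmidt norm $\|\cdot\|_2$.

**Assumption 1.1.** The matrix $H$ has density proportional to $\exp(-\frac{\beta N}2\Phi(H))$ on $\mathcal H$, where $\Phi\in C^2(\mathcal H)$ satisfies the following.

1. For a constant $K\ge1$ independent of $N$, and all $H,A\in\mathcal H$,
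$$K^{-1}\|A\|_2^2\le\nabla^2\Phi(H)[A,A]\le K\|A\|_2^2.$$
2. There is a group $\Gamma$ of orthogonal ($\beta=1$) or unitary ($\beta=2$) matrices, acting irreducibly on $\mathbb F^N$, such that $\Phi(UHU^*)=\Phi(H)$ for all $U\in\Gamma$.

The Gaussian ensembles, denoted G$\beta$E, correspond to $\Phi(H)=\frac12\operatorname{Tr}H^2$. Condition 1 passes to marginals [BL], which gives the last two of the following examples.

- For $\beta=1$, take $\Phi(H)=\operatorname{Tr}f(H)+N^{-1}\sum_{i,j}f_{i-j}(\sqrt NH_{ij})$, with indices modulo $N$. Here all functions are smooth, $0\le f''\le C$, and the $f_k$ are even with $C^{-1}\le f_k''\le C$. The group is generated by the cyclic shift and the diagonal sign matrices. This couples a Wigner weight and an invariant weight at arbitrary strength.
- Let $N=2^n$ and suppose Condition 1 holds. It suffices that the law of the coefficients of $H$ in the Pauli basis be invariant under sign changes.
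- Suppose Condition 1 holds and the law is invariant under simultaneous permutations of rows and columns. Then the compression of $H$ to $(1,\dots,1)^\perp$ satisfies the assumption.
- Suppose a tuple of matrices satisfies Condition 1 jointly and is invariant under simultaneous conjugation by $\Gamma$. Then each matrix satisfies the assumption.

We order the eigenvalues as $\lambda_1\ge\dots\ge\lambda_N$ and write $u_i$ for the eigenvectors. The only input needed about the Gaussian ensembles is the following special case of [SX, Theorem 1.3]; see also [JM].

**Theorem 1.2 (Gaussian ensembles).** *For fixed $r_0\in\mathbb R$ and $\omega>0$, and large $N$,*
$$\sup_{r>r_0}\big|\mathbb P^{\mathrm G\beta\mathrm E}\big(N^{2/3}(\lambda_1-2)\le r\big)-\mathrm{TW}_\beta(r)\big|\le N^{-1/3+\omega}.$$

Our main result is the following.

**Theorem 1.3 (Edge universality).** *There is an absolute constant $c>0$ with the following property. Under Assumption 1.1 there are deterministic $E_N\in\mathbb R$ and $\gamma_N\asymp1$ such that, for $N\ge N_0(K)$, $k\le N^c$ and $r\in\mathbb R^k$, the functions*
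$$\mathsf F(r)=\mathbb P\big(\gamma_NN^{2/3}(\lambda_i-E_N)\le r_i,\ i\le k\big),\qquad \mathsf G(r)=\mathbb P^{\mathrm G\beta\mathrm E}\big(N^{2/3}(\lambda_i-2)\le r_i,\ i\le k\big)$$
*satisfy*
$$\mathsf G(r-N^{-c}\mathbf 1)-N^{-c}\le\mathsf F(r)\le\mathsf G(r+N^{-c}\mathbf 1)+N^{-c}.\tag{1.3}$$
*Moreover, (1.2) holds for $N\ge N_0(K,r_0)$. The same is true for $-H$.*

To state the main technical result, let $L=\mathbb E\lambda_1$. Fix a smooth $\varrho\ge0$ with $\varrho(t)=1/(1+t)$ for $t\ge-1/2$ and $\varrho(t)=0$ for $t\le-1$. For $w>0$, and with $\operatorname{tr}=N^{-1}\operatorname{Tr}$, set

$$R=R(w)=\frac1w\,\varrho\Big(\frac{L-H}w\Big),\qquad g_p=\operatorname{tr}R^p,\qquad\kappa_p=\kappa_p(w)=\mathbb Eg_p.$$

Thus $R$ is the resolvent $(L+w-H)^{-1}$ whenever $\lambda_1\le L+w/2$.

A map $y:\mathcal H\to\mathcal H$ is *equivariant* if $y(UHU^*)=Uy(H)U^*$ for $U\in\Gamma$. A quantity is *negligible* if it is at most $\exp(-N^{c})$ for some $c>0$ and large $N$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

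**Theorem 1.4 (Resolvent estimates at the edge).** *Under Assumption 1.1, for any $\omega>0$, the following hold uniformly in $N^{-2/3+\omega}\le w\le1$.*

*(i) We have $|\lambda_1-L|\le w/2$ w.o.p.*

*(ii) For $p=2,3,4$ we have $\kappa_p\asymp w^{3/2-p}$. For $1\le p\le4$ we have $|g_p-\kappa_p|\le N^{-1/2}w^{3/4-p}$ w.o.p.*

*(iii) For every equivariant $1$-Lipschitz map $y$,*
$$\min_{b\in\mathbb R}\ \mathbb E\|R(y(H)-b)R\|_2^2\le CN/w.$$

**Remark 1.5.** The proof also gives $\lambda_k\ge L-C(k/N)^{2/3}$ w.o.p. for $k\ge N^\omega$. With (iii) it follows that, for some deterministic $b$,
$$\mathbb E\,k^{-2}\sum_{i,j\le k}|u_i^*y(H)u_j-b\delta_{ij}|^2\le C/N.$$
This is an averaged form of eigenstate thermalization, proved for Wigner matrices and deterministic observables in [CES]. Here the observable may depend on $H$.

**Remark 1.6.** None of the hypotheses can simply be dropped. Without Condition 2, a rank one shift of the GUE changes the limit [Pe]. Without the upper bound on $\nabla^2\Phi$, one can approximate a hard wall inside the semicircle. Without the lower bound, higher order analogues of the Tracy–Widom laws occur [CIK].

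### 1.2. Organization of the paper and outline of proofs

Section 2 collects standard tools. The proof then has four parts.

1. In Section 3 we deduce Theorem 1.3 from Theorem 1.4. Part (iii), applied to the force, reduces the loop equations near the edge to the Gaussian ones. Bourgade and Huang [BH] showed that the limiting equations characterize the Airy process. To obtain a rate we argue directly. We derive rigidity from the loop equations, in the spirit of [BMP], pass to local Gibbs measures as in [BEY], and compare these by monotonicity.
2. In Section 4 we prove Theorem 1.4 by induction on the scale, using two functional inequalities. They show that $\kappa_2(w)^{-2}$ has derivative of order one, which expresses the square root edge.
3. In Section 5 we prove the first inequality, a superconcentration bound in the sense of [Ch]. It combines the Helffer–Sjöstrand method [HS, BK], Eldan's stochastic localization [El] and a Wegner-type estimate in the spirit of [ESY].
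4. In Section 6 we prove the second inequality with the probe vectors. It is a Poincaré inequality with a matrix weight. Such inequalities were derived from a curvature condition in [CE], but our argument is different.

*Notation.* The operator norm is $\|\cdot\|$. Constants, including those in $\lesssim$ and $\asymp$, may depend on $K$ and on exponents that have been fixed. We always take $N$ large. The letter $\tau$ denotes negligible quantities. If a random variable has second moment at most $N^C$, an event of negligible probability contributes a negligible amount to its mean. We use this without comment.

## 2. Preliminaries

### 2.1. Log-concave measures

Let $\nu\propto\mathrm e^{-\psi}$ be a probability measure on a convex subset of $\mathbb R^d$. Suppose $\nabla^2\psi\ge\mathcal A\ge a>0$ for a constant matrix $\mathcal A$. The Brascamp–Lieb and logarithmic Sobolev inequalities [BL, BGL] state that

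$$\operatorname{Var}_\nu f\le\mathbb E_\nu\langle\nabla f,\mathcal A^{-1}\nabla f\rangle,\qquad\operatorname{Ent}(\nu'|\nu)\le\frac1{2a}\mathbb E_{\nu'}\Big|\nabla\log\frac{\mathrm d\nu'}{\mathrm d\nu}\Big|^2.\tag{2.1}$$

A $1$-Lipschitz function deviates from its mean by $t$ with probability at most $2\mathrm e^{-at^2/2}$. Also, for every log-concave $\nu$ and every polynomial $p$ of degree at most $8$,

$$\mathbb E_\nu p^2\le C(\mathbb E_\nu|p|)^2\tag{2.2}$$

with an absolute constant $C$ [CW].

A self-adjoint matrix commuting with $\Gamma$ is a scalar. Hence $\mathbb EH$ is a scalar, and after a shift we assume $\mathbb EH=0$. The force
$$B=\nabla\Phi(H)$$
is equivariant and $K$-Lipschitz, and $\mathbb EB=0$. Concentration and a net on the unit sphere give

$$\mathbb P(\|H\|+\|B\|>t)\le\mathrm e^{-cNt^2},\qquad t\ge C_0.\tag{2.3}$$

The next lemma is a version of the variance bounds in [HS] and [BK, Proposition 10].

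**Lemma 2.1.** *Let $\nu$ be as above, with $\psi\in C^2$ and $\mathcal A\ge1$. Suppose its support is $\mathbb R^d$ or a compact convex body with smooth boundary. For every $M$-Lipschitz $f$ there is a vector field $\xi$ with $|\xi|\le\sqrt d\,M$ and*
$$\operatorname{Var}_\nu f\le\mathbb E_\nu\langle\nabla f,\xi\rangle=\mathbb E_\nu|\nabla\xi|^2+\mathbb E_\nu\langle\xi,\mathcal A\xi\rangle.$$
*Here $|\nabla\xi|^2$ is the sum of the squares of all partial derivatives of all components.*

*Proof.* Let $\mathcal L=-\Delta+\nabla\psi\cdot\nabla$ with Neumann boundary conditions, and solve $\mathcal L\phi=f-\mathbb E_\nu f$. The integrated Bochner formula, whose boundary term is nonnegative by convexity, gives
$$\mathbb E_\nu(\mathcal L\phi)^2\ge\mathbb E_\nu|\nabla^2\phi|^2+\mathbb E_\nu\langle\nabla\phi,\mathcal A\nabla\phi\rangle.$$
Therefore
$$\operatorname{Var}_\nu f=2\mathbb E_\nu\langle\nabla f,\nabla\phi\rangle-\mathbb E_\nu(\mathcal L\phi)^2\le\sup_\xi\mathbb E_\nu\big[2\langle\nabla f,\xi\rangle-|\nabla\xi|^2-\langle\xi,\mathcal A\xi\rangle\big].$$
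The supremum is attained at $\xi=(\mathcal L+\mathcal A)^{-1}\nabla f$, with $\mathcal L$ acting componentwise, and has the stated value. In an eigenbasis of $\mathcal A$, the maximum principle bounds each component of $\xi$ by $M$. ∎

### 2.2. Loop equations

Let $f$ be a smooth function on $\mathbb R$ and $F$ a smooth symmetric function of the eigenvalues, both bounded with bounded derivatives. Integration by parts along the vector field $Ff(H)$ gives

$$\mathbb E[F\operatorname{tr}Bf(H)]=\frac1{N^2}\mathbb E\Big[F\sum_{i,j}\frac{f(\lambda_i)-f(\lambda_j)}{\lambda_i-\lambda_j}+\Big(\frac2\beta-1\Big)F\sum_if'(\lambda_i)+\frac2\beta\sum_if(\lambda_i)\partial_iF\Big].\tag{2.4}$$

The terms with $i=j$ are read as $f'(\lambda_i)$. In particular, if $N^{-1}\le w\le1$ and $\lambda_1\le L+w/2$ w.o.p., then

$$\mathbb E\operatorname{tr}BR^p=\sum_{a=1}^p\mathbb E[g_ag_{p+1-a}]+O(\kappa_{p+1}/N).\tag{2.5}$$

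### 2.3. Monotonicity of log-gases

Let $I=(l,r]$ and let $W$ be continuous on $I$. When it can be normalized, let $\mu[I,W]$ be the probability measure on $\{r\ge x_1>\dots>x_n>l\}$ with density proportional to
$$\prod_{i<j}(x_i-x_j)^\beta\prod_i\exp\Big(\beta\int_r^{x_i}W\Big).$$

**Lemma 2.2.** *If $l_1\le l_2$, $r_1\le r_2$ and $W_1\le W_2$ on $I_1\cap I_2$, then $\mu[I_2,W_2]$ stochastically dominates $\mu[I_1,W_1]$ in the coordinatewise order.*

*Proof.* By the Holley–Preston criterion [KR], it suffices that the densities satisfy
$$p_1(x\wedge x')\,p_2(x\vee x')\ge p_1(x)\,p_2(x').$$
Each factor $(x_i-x_j)_+^\beta$ satisfies this inequality because $t_+^\beta$ is log-concave. For the one-particle factors it is an equality if $x_i\le x_i'$. If $x_i>x_i'$ and the right side is nonzero, both points lie in $I_1\cap I_2$, and the inequality follows from $W_1\le W_2$. ∎

## 3. Proof of Theorem 1.3

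In this section we assume Theorem 1.4. Let $T=N^\delta$, where $\delta<1/100$ is a small absolute constant fixed in the proof of Lemma 3.2.

### 3.1. Linearizing the force

Set $w=N^{-7/12}$ and $z=L+w$. Let $b$ be the minimizer in Theorem 1.4(iii) for the map $B$, and put
$$Y=R(B-b)R,\qquad U_p=\operatorname{tr}R^p(B-b).$$
Then $\mathbb E\|Y\|_2^2\lesssim N/w$ and $\mathbb EU_4=0$. In particular $|b|\lesssim1$ by (2.3). From (2.5) and Theorem 1.4(ii),

$$\mathbb EU_p=\sum_{a=1}^p\kappa_a\kappa_{p+1-a}-b\kappa_p+O(N^{-1}w^{1/2-p}),\qquad p\le4.\tag{3.1}$$

The error is $o(w^{2-p})$. Write $G=b/2-\kappa_1$. The case $p=4$ gives $G\kappa_4=(1+o(1))\kappa_2\kappa_3$, so $G\asymp\sqrt w$. The cases $p=2$ and $p=1$ then give
$$-\mathbb EU_2=2G\kappa_2+o(1)\asymp1,\qquad\mathbb EU_1+b^2/4=G^2+o(w)\asymp w.$$
Define $\gamma$ and $E$ by
$$\gamma^3=-\mathbb EU_2,\qquad\gamma^3(z-E)=\mathbb EU_1+b^2/4.$$
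Thus $\gamma\asymp1$ and $z-E\asymp w$. The error in linearizing the force is
$$\mathfrak e(\zeta)=\operatorname{tr}\big[(\zeta-H)^{-1}(B-b)\big]+b^2/4-\gamma^3(\zeta-E).$$

**Lemma 3.1.** *There is a random variable $Z$ with $\mathbb EZ^2\lesssim1$ such that, on the event $\lambda_1\le L+w/2$ and for $|\zeta-z|\lesssim w$,*
$$|\mathfrak e(\zeta)|\le N^{-2/3-1/24}Z\,\big(1+N^{-2/3}\|(\zeta-H)^{-1}\|_2\big).\tag{3.2}$$
*Moreover, with $w_*=N^{-2/3}T^{1/2}$,*
$$|L-E|\lesssim w_*,\qquad|\kappa_1(w_*)-b/2|\lesssim\sqrt{w_*}.\tag{3.3}$$

*Proof.* On this event, two applications of the resolvent identity give
$$\mathfrak e(\zeta)=(U_1-\mathbb EU_1)-(\zeta-z)(U_2-\mathbb EU_2)+(\zeta-z)^2\operatorname{tr}\big[(\zeta-H)^{-1}Y\big].$$
On the same event,
$$N\nabla U_1=Y+(\nabla^2\Phi)R,\qquad N\nabla U_2=RY+YR+(\nabla^2\Phi)R^2,$$
where $\nabla^2\Phi$ acts as an operator on $\mathcal H$. By (2.1),
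$$\operatorname{Var}U_1+w^2\operatorname{Var}U_2\lesssim N^{-2}w^{-1}=N^{-17/12}.$$
The last term of $\mathfrak e(\zeta)$ is at most $Cw^2N^{-1}\|Y\|_2\|(\zeta-H)^{-1}\|_2$. The factor $w^2N^{-1}\|Y\|_2$ has $L^2$ norm $O(N^{-11/8})$. This proves (3.2).

Let $G_j=b/2-\kappa_1(jw_*)$ for $j=1,2$. Use (2.5) with $p=1$ at the scale $jw_*$, and (3.2) at $\zeta=L+jw_*$. With Theorem 1.4(ii), these give
$$G_j^2=\gamma^3(L+jw_*-E)+O(w_*).$$
Hence $G_2^2-G_1^2=O(w_*)$. On the other hand, $G_2-G_1=\int_{w_*}^{2w_*}\kappa_2+O(\tau)\asymp\sqrt{w_*}$. It follows that $|G_1|\lesssim\sqrt{w_*}$, and then that $|L-E|\lesssim w_*$. ∎

### 3.2. Rigidity near the edge

Introduce the microscopic variables
$$x_i=\gamma N^{2/3}(\lambda_i-E),\qquad\varphi=\frac{N^{1/3}b}{2\gamma},\qquad m(x)=\sum_i\frac1{x-x_i}-\varphi.$$
If $x=\gamma N^{2/3}(\zeta-E)$, then $m(x)=\gamma^{-1}N^{1/3}\big(\operatorname{tr}(\zeta-H)^{-1}-b/2\big)$. Put $a_j=-(3\pi j/2)^{2/3}$ and
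$$\mathcal D=\{x\in\mathbb C:\ T\le|x|\le T^8,\ \operatorname{Im}x\ge T^{-1/4}\}.$$

**Lemma 3.2.** *With probability at least $1-T^{-1}$ we have $x_1<T$,*
$$|m(x)+\sqrt x|\lesssim T^{1/8}/\operatorname{Im}x\qquad\text{for all }x\in\mathcal D,\tag{3.4}$$
*and*
$$|x_j-a_j|\lesssim T^{-1/4}\qquad\text{whenever }2T\le|a_j|\le T^7.\tag{3.5}$$

*Proof.* Let $x_*$ correspond to $\zeta=L+w_*$. By (3.3) and Theorem 1.4, we have $|x_*|\lesssim T^{1/2}$ and, w.o.p.,
$$x_1<x_*,\qquad|m(x_*)|\lesssim T^{1/4},\qquad\sum_i(x_*-x_i)^{-2}\lesssim1.$$
For $x\in\mathcal D$ we have $|x_*-x_i|\le T^9|x-x_i|$. Hence, w.o.p.,
$$|m(x)|+\sum_i|x-x_i|^{-2}\lesssim T^{18}\qquad\text{on }\mathcal D.\tag{3.6}$$

Fix $x\in\mathcal D$, and write $\eta=\operatorname{Im}x$ and $Q=m(x)^2-x$. Equation (2.4) with $f(\lambda)=(\zeta-\lambda)^{-1}$ becomes
$$\mathbb E\Big[\Big(Q-\Big(\frac2\beta-1\Big)m'\Big)F\Big]+\frac2\beta\,\mathbb E\sum_i\frac{\partial_{x_i}F}{x-x_i}=\gamma^{-2}N^{2/3}\,\mathbb E[\mathfrak e(\zeta)F].$$
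Take $F=Q^{p-1}\bar Q^p$. We have $\partial_{x_i}Q=2m/(x-x_i)^2$ and $\sum_i|x-x_i|^{-2}\le|m|/\eta$. With (3.2) and (3.6) this yields
$$\mathbb E|Q|^{2p}\lesssim\mathbb E\Big[\frac{|m|}\eta|Q|^{2p-1}+\frac{|m|^2}{\eta^2}|Q|^{2p-2}\Big]+N^{-1/24}T^{100p}.$$
Choose $p=1000$, and then $\delta$ so small that the last term is at most $T^{-8p}$. On $\mathcal D$ we have $\eta^{-1}\le|x|^{1/2}$ and $|x|^{1/2}/\eta\ge T^{-4}$. Since $|m|\le|x|^{1/2}+|Q|^{1/2}$, Young's inequality gives
$$\mathbb E|Q|^{2p}\lesssim(|x|^{1/2}/\eta)^{2p}.$$

Apply Markov's inequality on a net of mesh $T^{-50}$, and use (3.6) between its points. With probability at least $1-T^{-2}$,
$$|Q|\le T^{1/8}|x|^{1/2}/\eta\le T^{-1/8}|x|\qquad\text{on }\mathcal D.$$
So $m=\pm(1+o(1))\sqrt x$, with a constant sign on the connected set $\mathcal D$. The sign is negative because $\operatorname{Im}m<0$. This proves (3.4).

Next let $\eta=T^{-1/4}$. For real $t$,
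$$\arg(t+\mathrm i\eta-x_i)-\pi\mathbf 1_{x_i>t}=\operatorname{Re}\frac\eta{t+\mathrm i\eta-x_i}+O\Big(\frac{\eta^2}{|t+\mathrm i\eta-x_i|^2}\Big).$$
Sum over $i$ and take the difference of the results at $-t$ and $t$. The terms containing $\varphi$ cancel, and
$$\pi\#\{i:-t<x_i\le t\}=\operatorname{Im}\int_{t+\mathrm i\eta}^{-t+\mathrm i\eta}m(x)\,\mathrm dx+O\big(\eta|m(t+\mathrm i\eta)|+\eta|m(-t+\mathrm i\eta)|\big).$$
For $T\le t\le2T^7$, integrate along the polygonal path through $t+\mathrm it$ and $-t+\mathrm it$. By (3.4), replacing $m$ by $-\sqrt x$ costs $O(T^{1/8}\log T)$. Since $x_1<T$,
$$\#\{i:x_i>-t\}=\frac2{3\pi}t^{3/2}+O(T^{-1/4}\sqrt t).$$
This implies (3.5). ∎

### 3.3. Comparison of local measures

Let $n$ and $n'$ be the largest indices with $|a_n|\le T^2$ and $|a_{n'}|\le T^7$. We freeze $(x_j)_{j>n}$. The field created by the frozen points, and its deterministic counterpart, are
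$$W(x)=\sum_{j>n}\frac1{x-x_j}-\varphi,$$
$$W_0(x)=\sum_{n<j\le n'}\frac1{x-a_j}+A_0,\qquad A_0=-\operatorname{Re}\Big(\sqrt{\mathrm iT^2}+\sum_{j\le n'}\frac1{\mathrm iT^2-a_j}\Big).$$

*Step 1: comparison of the fields.* Work on the event of Lemma 3.2, let $x_{n+1}<x\le T$, and substitute
$$\varphi=\operatorname{Re}\Big(\sum_j\frac1{\mathrm iT^2-x_j}-m(\mathrm iT^2)\Big)$$
into $W$. The resulting errors are as follows.

- The terms with $j>n'$ contribute $O(T^2\sum_{j>n'}x_j^{-2})$. This is $O(T^{-5}|m(\mathrm iT^7)|)=O(T^{-3/2})$.
- There are $O(T^{3/2})$ indices with $|a_j|<2T$, and they satisfy $|x_j|\le3T$. Replacing $x_j$ by $a_j$ in $(\mathrm iT^2-x_j)^{-1}$ for these indices costs $O(T^{-3/2})$.
- The same replacement for the other $j\le n'$ costs $O(T^{-1/4}\sum_j|\mathrm iT^2-a_j|^{-2})=O(T^{-5/4})$.
- Replacing $m(\mathrm iT^2)$ by $-\sqrt{\mathrm iT^2}$ costs $O(T^{-15/8})$.

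Consequently
$$W(x)=\sum_{n<j\le n'}\frac1{x-x_j}+A_0+O(T^{-5/4}).$$
The terms $n<j\le2n$ show that $-W_0'\gtrsim T^{-1}$ on $(a_{n+1},2T]$. Let $\rho=CT^{-1/4}$ with $C$ large. Then (3.5) gives $|x_{n+1}-a_{n+1}|\le\rho$ and

$$W(x)\ge W_0(x+\rho)\ \text{ on }(x_{n+1},T],\qquad W(x)\le W_0(x-\rho)\ \text{ on }(a_{n+1}+\rho,T].\tag{3.7}$$

Call a frozen configuration *good* if it has these three properties. Put
$$\mu=\mu[(x_{n+1},T],W],\qquad\mu_0=\mu[(a_{n+1},T],W_0].$$
For a good configuration, Lemma 2.2 places $\mu$ stochastically between the translates of $\mu_0$ by $-\rho$ and by $\rho$. The measure $\mu_0$ depends only on $\beta$ and $T$.

*Step 2: the conditional law is close to $\mu$.* Condition on the eigenvectors, on a good frozen configuration and on $x_1\le T$. Let $\nu$ be the conditional law of $(x_1,\dots,x_n)$. Its density is proportional to $\prod_{i<j}|\lambda_i-\lambda_j|^\beta\mathrm e^{-\beta N\Phi(H)/2}$, so
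$$\partial_{x_i}\log\frac{\mathrm d\nu}{\mathrm d\mu}=-\frac{\beta N^{1/3}}{2\gamma}\,u_i^*(B-b)u_i.$$
Here $z-\lambda_i\asymp w$ for $i\le n$, and therefore $\sum_{i\le n}|u_i^*(B-b)u_i|^2\lesssim w^4\|Y\|_2^2$.

The measure $\mu$ is uniformly log-concave with constant $cT^{-4}$, because $-W'\ge(T-x_{n+1})^{-2}$. By (2.1), the average of $\operatorname{Ent}(\nu|\mu)$ over the conditioning is at most
$$CT^4N^{2/3}w^4\,\mathbb E\|Y\|_2^2\lesssim T^4N^{-1/12}.$$
By Pinsker's inequality, the average total variation distance between $\nu$ and $\mu$ is $O(T^{-1})$.

*Step 3: conclusion.* For $k\le n$ and $r\in\mathbb R^k$, Steps 1 and 2 show that
$$\mu_0(x_i\le r_i-\rho,\ i\le k)-\frac CT\le\mathbb P(x_i\le r_i,\ i\le k)\le\mu_0(x_i\le r_i+\rho,\ i\le k)+\frac CT.$$
The G$\beta$E satisfies Assumption 1.1. So the same bounds hold for it, with the same $\mu_0$ and its own parameters $E^{\mathrm G},\gamma^{\mathrm G}$. Set
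$$\gamma_N=\gamma/\gamma^{\mathrm G},\qquad E_N=E+(2-E^{\mathrm G})/\gamma_N.$$
Then $\gamma_NN^{2/3}(\lambda_i-E_N)=x_i/\gamma^{\mathrm G}+N^{2/3}(E^{\mathrm G}-2)$. For the G$\beta$E, the same affine function of $x_i$ equals $N^{2/3}(\lambda_i-2)$. This proves (1.3) with errors $O(T^{-1/4})$.

Theorem 1.2 and the boundedness of the Tracy–Widom densities now give (1.2). We may take $c=\delta/5$. ∎

## 4. Proof of Theorem 1.4

### 4.1. The induction and two functional inequalities

**Definition 4.1.** An exponent $\alpha\in[0,2/3)$ is *admissible* if there is a constant $C$ such that, uniformly in $N^{-\alpha}\le s\le1$, w.o.p.
$$\lambda_1\le L+Cs\qquad\text{and}\qquad\#\{i:|\lambda_i-L|\le Cs\}\ge Ns^{3/2}.$$

By (2.3), the exponent $0$ is admissible. For the rest of the paper, fix an admissible $\alpha$ and $0<\epsilon<(2-3\alpha)/8$. Put
$$s_0=N^{-\alpha},\qquad w_0=N^{-1/2+\epsilon}s_0^{1/4},$$
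so that $N^{-2/3+\epsilon}\le w_0\le s_0$. For $w\in[w_0,1]$ define
$$s=\max(w,s_0),\qquad D=s+|L-H|,\qquad\|A\|_+=\|D^{-1/4}A\|_2.$$
Then $\|\cdot\|_+$ is a Hilbert norm on $\mathcal H$ that depends on $H$. Its dual norm $\|\cdot\|_-$ satisfies $\|A\|_-\le\|D^{1/4}A\|_2$. On the event $\lambda_1\le L+w/2$,

$$\|D^{1/4}R\|^2\lesssim\sqrt s/w^2\le N^{1-2\epsilon}.\tag{4.1}$$

The next two propositions hold uniformly in $w\in[w_0,1]$. The first improves the Poincaré inequality in directions that involve the edge eigenvectors.

**Proposition 4.2.** *There is a negligible $\tau$ such that every $M$-Lipschitz $f:\mathcal H\to\mathbb R$ satisfies*
$$\operatorname{Var}f\le\frac{C(\log N)^3}N\,\mathbb E\|\nabla f\|_-^2+\tau M^2.$$

**Proposition 4.3.** *For every equivariant $1$-Lipschitz map $y$,*
$$\min_{b\in\mathbb R}\mathbb E\|R(y(H)-b)R\|_2^2\lesssim N\,\mathbb Eg_2^2.\tag{4.2}$$
*Moreover,*
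$$\kappa_2\kappa_4\le3\kappa_3^2.\tag{4.3}$$

They are proved in Sections 5 and 6. We first record a consequence of Proposition 4.2 alone.

**Lemma 4.4.** *Let $f$ be $N^C$-Lipschitz. Suppose $\|\nabla f\|_-\le r$ w.o.p., where $r\ge N^{-C}$. Then $|f-\mathbb Ef|\le N^{-1/2+\epsilon/2}r$ w.o.p.*

*Proof.* Let $t$ be at least a median of $f$, and let $u>0$. The function $\min((f-t)_+,u)$ has variance at least $\frac12u^2\mathbb P(f\ge t+u)$. By Proposition 4.2, its variance is at most $C(\log N)^3N^{-1}r^2\mathbb P(f>t)+\tau$.

Taking $u=C'r(\log N)^{3/2}N^{-1/2}$, we obtain
$$\mathbb P(f>t+u)\le\tfrac12\mathbb P(f>t)+\tau.$$
Iterate this $N^{\epsilon/4}$ times, and do the same for $-f$. Then $f$ is within $O(N^{\epsilon/4}u)$ of its median w.o.p., and hence so is $\mathbb Ef$. ∎

Take $f=\lambda_1$ and $w=w_0$. Then $\nabla f=u_1u_1^*$, and admissibility gives $\|\nabla f\|_-\lesssim s_0^{1/4}$ w.o.p. Therefore

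$$|\lambda_1-L|\le w_0/4\qquad\text{w.o.p.}\tag{4.4}$$

### 4.2. The square root law

Let $w\in[w_0,1]$. By (4.4) and admissibility, $\kappa_2\gtrsim s^{-1/2}$. Up to negligible errors in expectations, we may use $\|R\|\le2/w$ and $\kappa_p'=-p\kappa_{p+1}$. We suppress these errors, since $\kappa_p\gtrsim1$. From $\nabla g_p=pR^{p+1}/N$, Proposition 4.2 and (4.1),

$$\operatorname{Var}g_p\lesssim\kappa_{2p}/N.\tag{4.5}$$

**Lemma 4.5.** *Uniformly in $w\in[w_0,1]$, we have $\kappa_3\asymp\kappa_2^3$ and $\kappa_4\asymp\kappa_2^5$.*

*Proof.* Let $q=\kappa_2\kappa_4/\kappa_3^2$ and $\ell=\kappa_3/\kappa_4$. By Cauchy–Schwarz and (4.3), $1\le q\le3$. We also have
$$\ell\gtrsim w,\qquad\kappa_{4+j}\lesssim w^{-j}\kappa_4\le w^{-j}\ell^{-2}\kappa_2\quad(j\ge0).$$

We estimate $J=\mathbb E\operatorname{tr}B(R^3-\ell R^4)$ in two ways. First, (2.5) and (4.5) give
$$J=(2\kappa_1\kappa_3+\kappa_2^2)-\ell(2\kappa_1\kappa_4+2\kappa_2\kappa_3)+\mathrm{Err}=\kappa_2^2(1-2/q)+\mathrm{Err},$$
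where
$$N|\mathrm{Err}|\lesssim\sqrt{\kappa_2\kappa_6}+\kappa_4+\ell\big(\sqrt{\kappa_2\kappa_8}+\sqrt{\kappa_4\kappa_6}+\kappa_5\big)\lesssim\kappa_2/w^2.$$
Since $Nw^2\kappa_2\gtrsim N^{2\epsilon}$, we have $|\mathrm{Err}|\lesssim N^{-2\epsilon}\kappa_2^2$. The same bounds give $\mathbb Eg_2^2\lesssim\kappa_2^2$.

Second, $\mathbb E\operatorname{tr}(R^3-\ell R^4)=0$. So for every scalar $b$,
$$J=\mathbb E\operatorname{tr}\big[R(B-b)R\,(R-\ell R^2)\big].$$
Here $\mathbb E\operatorname{tr}(R-\ell R^2)^2\le\kappa_2$. Cauchy–Schwarz and (4.2) therefore give $|J|\lesssim\kappa_2^{3/2}$.

Combining the two estimates and using $q\le3$, we find $|q-2|\lesssim\kappa_2^{-1/2}+N^{-2\epsilon}$. For $\sigma=\kappa_3/\kappa_2^3$, this says that
$$\Big|\frac{\mathrm d\log\sigma}{\mathrm d\log\kappa_2}\Big|=\frac32|q-2|\lesssim\kappa_2^{-1/2}+N^{-2\epsilon}.$$
At $w=1$, both $\sigma$ and $\kappa_2$ are of order one. As $w$ decreases to $w_0$, the quantity $\kappa_2$ increases and stays below $N^2$. Integration gives $\sigma\asymp1$ throughout. Finally, $\kappa_4=q\kappa_3^2/\kappa_2\asymp\kappa_2^5$. ∎

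It follows that $(\kappa_2^{-2})'=4\kappa_3/\kappa_2^3\asymp1$. By (4.4), the largest eigenvalue alone gives $\kappa_4(w_0)\gtrsim N^{-1}w_0^{-4}$. Hence
$$\kappa_2(w_0)^{-2}\lesssim s_1:=(Nw_0^4)^{2/5}=N^{-\alpha'},\qquad\alpha'=\tfrac25(1+\alpha-4\epsilon).$$
Since $s_1\ge2w_0$, we conclude that

$$\kappa_p(w)\asymp w^{3/2-p},\qquad p=2,3,4,\quad s_1\le w\le1.\tag{4.6}$$

### 4.3. Closing the induction

We show that $\alpha'$ is admissible. Let $M$ be a large constant and $s_1\le w\le1/M$.

The eigenvalues below $L-Mw$ contribute at most $4\kappa_2(Mw)$ to $\kappa_2(w)$. By (4.6), this is at most $\kappa_2(w)/2$ if $M$ is large. Every other eigenvalue contributes $O(N^{-1}w^{-2})$. So the expected number of eigenvalues within $Mw$ of $L$ is at least $cNw^{3/2}$.

Let $0\le\chi\le1$ be smooth, equal to one on $[-M,M]$ and supported in $[-2M,2M]$. The function $f=\|\chi((L-H)/w)\|_2$ satisfies
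$$\mathbb Ef^2\gtrsim Nw^{3/2},\qquad\|\nabla f\|_-\lesssim s^{1/4}/w\le N^{1/2-\epsilon}.$$
Lemma 4.4 gives $|f-\mathbb Ef|\le1$ w.o.p. Thus w.o.p. at least $cNw^{3/2}$ eigenvalues lie within $2Mw$ of $L$. Replacing $w$ by a constant multiple removes the factor $c$, and scales of order one are covered by (2.3). With (4.4), this proves that $\alpha'$ is admissible.

The map $\alpha\mapsto\frac25(1+\alpha)$ has the attracting fixed point $2/3$, and $\epsilon$ may be taken arbitrarily small. Hence every $\alpha<2/3$ is admissible.

Given $\omega$, choose $\alpha$ and $\epsilon$ with $s_1\le N^{-2/3+\omega}$. Part (i) of Theorem 1.4 follows from (4.4). Part (iii) follows from (4.2) and $\mathbb Eg_2^2\lesssim\kappa_2^2\asymp1/w$. The first claim in (ii) is (4.6).

For the second claim in (ii), apply Lemma 4.4 to $f=\|R\|_2$. By (4.1), we get $|f-\mathbb Ef|\le1$, and so $g_2\lesssim w^{-1/2}$, w.o.p. Consequently, w.o.p.,
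$$\|\nabla g_p\|_-\lesssim N^{-1/2-\epsilon}\|R^p\|_2\lesssim N^{-\epsilon}w^{3/4-p}.$$
A final application of Lemma 4.4 completes the proof of Theorem 1.4. ∎

## 5. Superconcentration: proof of Proposition 4.2

We prove Proposition 4.2 together with a conditional version needed in Section 6. Only the conditional version uses (4.4), so there is no circularity.

### 5.1. Probe vectors

Fix $w\in[w_0,1]$ and let $z=L+w$. Let $h,h'\in\mathbb F^N$ be independent of each other and of $H$, each with density proportional to $\mathrm e^{-\beta N|h|^2/2}$. Thus $\mathbb Ehh^*=N^{-1}I$. Define
$$v=(z-H)^{-1}h,\qquad v'=(z-H)^{-1}h',\qquad V=(v,v')\in\mathbb F^{N\times2}.$$
The conditional density of $H$ given $V$ is proportional to

$$\det(z-H)^{2\beta}\exp\Big(-\frac{\beta N}2\big[\Phi(H)+\|(z-H)V\|_2^2\big]\Big).\tag{5.1}$$

Choose a smooth convex $\chi_0\ge0$ that vanishes on $[-C_0,L+w_0/4]$ and exceeds one outside $[-C_0-1,L+w_0/2]$. The set
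$$\Omega=\{H:\operatorname{Tr}\chi_0(H)\le1\}$$
is compact, convex and conjugation invariant, and has smooth boundary. It does not depend on $w$. By (2.3) and (4.4), $H\in\Omega$ w.o.p. We write $\mathbb E_\Omega$ and $\operatorname{Var}_\Omega$ when conditioning on this event.

On $\Omega$ we have $R=(z-H)^{-1}>0$, and $\log\det(z-H)$ is concave. Hence minus the logarithm of (5.1) has Hessian at least

$$\mathcal A_V[A,A]=\frac{\beta N}{2K}\|A\|_2^2+\beta N\|AV\|_2^2.\tag{5.2}$$

For a Lipschitz map $y:\Omega\to\mathbb F^{N\times N}$, not necessarily equivariant, set
$$X_y=v^*y(H)v',\qquad[y]=\sup_\Omega\|y\|_2+\operatorname{Lip}(y).$$
Gradients are taken in $H$ with $V$ fixed. For complex-valued functions, variances and squared gradient norms are summed over the real and imaginary parts.

**Lemma 5.1.** *There is a negligible $\tau$ such that, for all such $y$ and all $w\in[w_0,1]$,*
$$\mathbb E_\Omega\operatorname{Var}_\Omega(X_y\mid V)\le\frac{C(\log N)^3}N\,\mathbb E_\Omega\|\nabla X_y\|_-^2+\tau[y]^2.$$

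### 5.2. Predictable vectors have small overlap with the edge

Let $\mathcal W_t$ be an independent standard Brownian motion in $\mathcal H$, and put
$$\theta_t=tH+(\beta N/2)^{-1/2}\mathcal W_t,\qquad\mathcal F_t=\sigma(V,\theta_u:u\le t).$$
The conditional density of $H$ given $\mathcal F_t$ is proportional to (5.1) multiplied by
$$\exp\Big(\frac{\beta N}2\Big[\operatorname{Tr}\theta_tH-\frac t2\|H\|_2^2\Big]\Big).$$
Let $P_r$ be the spectral projection of $H$ for the interval $[L-r,L+r]$.

**Lemma 5.2.** *Let $e$ be an $\mathcal F_t$-measurable unit vector orthogonal to $v$ and $v'$. Uniformly in $e$, $t\ge0$ and $r\in[s_0,1]$,*
$$|P_re|^2\lesssim(1+t)\sqrt r\qquad\text{w.o.p.}$$
*The same holds if $V$ is omitted from $\mathcal F_t$ and the orthogonality condition is dropped.*

*Proof.* We do not condition on $\Omega$ in this proof. Let $H'$ be the compression of $H$ to $e^\perp$. Condition on $\mathcal F_t$, $H'$, $e^*He$ and $V^*He$. The remaining variable is the component $x$ of $He$ in $\{e,v,v'\}^\perp$.

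The matrix $HV$ does not depend on $x$. So $x$ has density proportional to $p(x)\mathrm e^{-\psi(x)}$, where $\psi$ is convex with $\nabla^2\psi\le\Lambda:=CN(1+t)$. The factor $p=\det(z-H)^{2\beta}$ is a nonnegative polynomial in $x$ of degree at most $8$.

Let $\mathcal S$ be the intersection of $\{v,v'\}^\perp$ with the spectral subspace of $H'$ for $[L-Cr,L+Cr]$. By admissibility and interlacing, its dimension $k$ is at least $Nr^{3/2}-3$ w.o.p.

A probability density $\mathrm e^{-\psi}$ on $\mathbb R^d$ with $\nabla^2\psi\le\Lambda$ is bounded by $(\Lambda/2\pi)^{d/2}$, as one sees by integrating the quadratic upper bound for $\psi$. Apply this to the component $x_{\mathcal S}$ given the other components, under the law proportional to $\mathrm e^{-\psi}$. For a small constant $c$, the event $|x_{\mathcal S}|^2\le ck/\Lambda$ then has probability at most $\mathrm e^{-2k}$. By Cauchy–Schwarz and (2.2), it has probability at most $C\mathrm e^{-k}$ once the factor $p$ is included. Since $Nr^{3/2}\ge N^{1-3\alpha/2}$, we obtain
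$$|x_{\mathcal S}|^2\gtrsim r^{3/2}/(1+t)\qquad\text{w.o.p.}$$

For $\zeta=L+\mathrm ir$, the imaginary part of the Schur complement formula gives
$$|e^*(H-\zeta)^{-1}e|^{-1}\gtrsim|x_{\mathcal S}|^2/r.$$
Hence $|P_re|^2\le2r\,|e^*(H-\zeta)^{-1}e|\lesssim(1+t)\sqrt r$. Without $V$, the proof is the same with $p=1$. ∎

### 5.3. Proof of Lemma 5.1 and Proposition 4.2

We begin with Lemma 5.1. All expectations, including conditional ones, are taken given $\Omega$. Lemma 5.2 remains valid because $\mathbb P(\Omega)\ge1/2$.

Normalize $[y]=1$, and let $f$ be the real or imaginary part of $X_y$. For each $V$ with $\|V\|_2\le N$, apply Lemma 2.1 to the conditional law of $H$, with $\mathcal A=\mathcal A_V$. For the other $V$, whose contribution to the variance is negligible, put $\xi=0$. We obtain $\xi=\xi(H,V)\in\mathcal H$ with $\|\xi\|_2\le N^C$ and

$$\mathbb E\operatorname{Var}(f\mid V)\le\mathcal J+\tau,\qquad\mathcal J:=\mathbb E\langle\nabla f,\xi\rangle\gtrsim\mathbb E\big[|\nabla\xi|^2+N\|\xi\|_2^2+N\|V^*\xi\|_2^2\big].\tag{5.3}$$

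We claim the Hardy-type inequality

$$\mathbb E\|\xi\|_+^2\le C(\log N)^3\mathcal J/N+\tau.\tag{5.4}$$

By Cauchy–Schwarz, $\mathcal J^2\le\mathbb E\|\nabla f\|_-^2\,\mathbb E\|\xi\|_+^2$. Together with (5.4) and Young's inequality, this proves the lemma.

To prove (5.4), write $\xi=\xi^\parallel+\xi^\perp$ by projecting the columns of $\xi$ onto $\operatorname{span}(v,v')$ and its orthogonal complement.

*The parallel part.* W.o.p., at least $Ns^{3/2}$ eigenvalues of $R^2$ exceed $cs^{-2}$. Gaussian concentration for $h,h'$ then gives $V^*V\gtrsim s^{-1/2}$ w.o.p. On this event,
$$\|\xi^\parallel\|_+^2\le s^{-1/2}\|\xi^\parallel\|_2^2\lesssim\|V^*\xi\|_2^2.$$
By (5.3), $\mathbb E\|\xi^\parallel\|_+^2\lesssim\mathcal J/N+\tau$.

*The orthogonal part.* Let $\xi_j=\mathbb E[\xi^\perp\mid\mathcal F_{2^j}]$ for $0\le j\le j_*:=\lceil\log_2N\rceil$. Given $\mathcal F_t$, the law of $H$ is uniformly log-concave with constant $cN(1+t)$. So (2.1) and (5.3) give
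$$\mathbb E\|\xi_0\|_2^2\lesssim\mathcal J/N,\qquad\mathbb E\|\xi^\perp-\xi_j\|_2^2\lesssim2^{-j}\mathcal J/N.$$
The second bound also holds for the martingale increment $\xi_{j+1}-\xi_j$. The columns of this increment are $\mathcal F_{2^{j+1}}$-measurable, orthogonal to $v,v'$, and bounded by $N^C$. Applying Lemma 5.2 to each column gives, for $r\in[s,1]$,
$$\mathbb E\|P_r(\xi_{j+1}-\xi_j)\|_2^2\lesssim2^j\sqrt r\cdot2^{-j}\mathcal J/N+\tau=\sqrt r\,\mathcal J/N+\tau.$$
The same bound holds for $P_r\xi_0$. It holds for $P_r(\xi^\perp-\xi_{j_*})$ because $2^{-j_*}\le\sqrt r$. Summing in $L^2$, we get
$$\mathbb E\|P_r\xi^\perp\|_2^2\lesssim(\log N)^2\sqrt r\,\mathcal J/N+\tau.$$
Finally, $D^{-1/2}\lesssim1+\sum_rr^{-1/2}P_r$, where $r$ runs over the $O(\log N)$ numbers $2^is\le1$, $i\ge0$. This proves (5.4), and with it Lemma 5.1.

For Proposition 4.2, run the same argument on all of $\mathcal H$, with no probes and no conditioning on $\Omega$. Normalize $M=1$, take $\mathcal A=\beta N/(2K)$ and $\xi^\perp=\xi$, and use the last sentence of Lemma 5.2. ∎

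## 6. A weighted Poincaré inequality: proof of Proposition 4.3

In this section all expectations are conditional on $\Omega$, and $\|\cdot\|_{L^2}$ refers to the joint law of $(H,V)$. For a Lipschitz map $y:\Omega\to\mathbb F^{N\times N}$, define
$$\Delta_w(y)^2=\min_e\|X_{y-e}\|_{L^2}^2=N^{-2}\min_e\mathbb E\|R(y-e)R\|_2^2,$$
$$\mathcal E_w(y)=N^{-1}\mathbb E\|\nabla X_y\|_-^2=N^{-3}\,\mathbb E\sum_a\|R(\partial_{A_a}y)R\|_2^2.$$
The minimum is over deterministic matrices $e$. The family $(A_a)$ is an orthonormal basis of $\mathcal H$ for $\|\cdot\|_+$, and depends on $H$ only.

If $w\le w'\le\min(2w,1)$, then $R(w')\le R(w)\le3R(w')$ on $\Omega$, and the two weights $D$ agree up to a factor two. All these matrices commute, so

$$\Delta_w(y)\lesssim\Delta_{w'}(y),\qquad\mathcal E_{w'}(y)\lesssim\mathcal E_w(y).\tag{6.1}$$

### 6.1. The probes carry little information

For fixed $H$, let $\Pi$ be the orthogonal projection, in $L^2$ of the Gaussian law of $V$ given $H$, onto the forms $X_M=v^*Mv'$ with $M\in\mathbb F^{N\times N}$. The next lemma says that the projection of a function of $V$ alone depends only weakly on $H$.

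**Lemma 6.1.** *Let $d=d(V)$ satisfy $|d|\le M_0|v||v'|$. Then $\Pi d=X_{\tilde y}$ for a map $\tilde y$ with*
$$[\tilde y]\le N^CM_0,\qquad\mathcal E_w(\tilde y)\lesssim N^{-2\epsilon}\|d\|_{L^2}^2.$$

*Proof.* Since $\mathbb E[vv^*\mid H]=R^2/N$, we have
$$\tilde y(H)=N^2(z-H)^2\,\mathbb E[d(V)\,vv'^*\mid H]\,(z-H)^2.$$
Differentiating the Gaussian density of $V$ in $H$ shows that $\tilde y$ is smooth and $[\tilde y]\le N^CM_0$.

Now fix $H$. Until the last line of the proof, expectations and $L^2$ norms are conditional on $H$. The derivative of the log-density of $V$ in a direction $A\in\mathcal H$ is
$$S_A=q_A(h)+q_A(h'),\qquad q_A(h)=\beta\big(Nh^*C_Ah-\operatorname{Tr}C_A\big),\qquad C_A=\tfrac12(AR+RA).$$
The centered quadratic form $q_A$ lies in the second Wiener chaos. By (4.1),

$$\mathbb Eq_A^2=2\beta\|C_A\|_2^2\lesssim\|RA\|_2^2\lesssim N^{1-2\epsilon}\|A\|_+^2.\tag{6.2}$$

For every constant matrix $M$ we have $\mathbb E[(d-X_{\tilde y})\overline{X_M}]=0$, identically in $H$. Differentiating gives
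$$\mathbb E[X_{\partial_A\tilde y}\overline{X_M}]=\mathbb E[(d-\Pi d)S_A\overline{X_M}].$$
Take $A=A_a$ and $M=\partial_{A_a}\tilde y(H)$, write $Z_a=X_M$, and sum over $a$. This yields

$$\sum_a\|Z_a\|_{L^2}^2\le\|d\|_{L^2}\Big\|(1-\Pi)\sum_aS_{A_a}Z_a\Big\|_{L^2}.\tag{6.3}$$

Each $Z_a$ has the form $h^*M_ah'$. As a function of $h$, the product $q_{A_a}(h)Z_a$ has components in the first and third chaos only. The first chaos component is a multiple of $h^*C_{A_a}M_ah'$, so it is annihilated by $1-\Pi$.

The third chaos component is the symmetrization of $q_{A_a}\otimes Z_a$. After summation over $a$, its norm is at most $\sqrt3\,\|\sum_aq_{A_a}\otimes Z_a\|$, where the norm is that of the Hilbert tensor product. By (6.2), the Gram matrix of the $q_{A_a}$ has operator norm $O(N^{1-2\epsilon})$. The terms $q_{A_a}(h')Z_a$ are treated in the same way. Hence
$$\Big\|(1-\Pi)\sum_aS_{A_a}Z_a\Big\|_{L^2}^2\lesssim N^{1-2\epsilon}\sum_a\|Z_a\|_{L^2}^2.$$
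With (6.3), this gives $\sum_a\|Z_a\|_{L^2}^2\lesssim N^{1-2\epsilon}\|d\|_{L^2}^2$. It remains to average over $H$ and divide by $N$. ∎

### 6.2. The best predictor is almost a constant form

**Lemma 6.2.** *There is a negligible $\tau$ such that, for all $w\in[w_0,1]$ and all Lipschitz $y$,*
$$(1-N^{-\epsilon})\Delta_w(y)^2\le\mathbb E\operatorname{Var}(X_y\mid V)+\tau[y]^2.\tag{6.4}$$

*Proof.* We prove (6.4) by repeatedly halving $w$, together with the auxiliary inequality

$$\Delta_w(y)^2\le(\log N)^4\mathcal E_w(y)+\tau_w[y]^2\qquad\text{for all Lipschitz }y.\tag{6.5}$$

At $w=1$, both $R$ and $D$ are comparable to the identity on $\Omega$. So (6.5) holds there with $\tau_1=0$, by (2.1).

Suppose that (6.5) holds at $w'=\min(2w,1)$. Let $e$ be the minimizer in $\Delta_w(y)$. It satisfies $\|e\|_2\le N^C[y]$, because $c\le R\le2/w$ on $\Omega$. Put
$$X=X_{y-e},\qquad d=\mathbb E[X\mid V].$$
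Then $|d|\le N^C[y]\,|v||v'|$, so Lemma 6.1 provides $\tilde y$ with $\Pi d=X_{\tilde y}$.

We have $\Pi X=X$. By the choice of $e$, the variable $X$ is orthogonal to $X_M$ for every deterministic $M$. Therefore
$$\|d\|_{L^2}^2=\mathbb E[X\bar d\,]=\mathbb E[X\overline{X_{\tilde y}}]\le\Delta_w(y)\,\Delta_w(\tilde y).$$
By (6.1), the induction hypothesis and Lemma 6.1,
$$\Delta_w(\tilde y)\lesssim(\log N)^2N^{-\epsilon}\|d\|_{L^2}+N^C\sqrt{\tau_{w'}}\,[y].$$
Young's inequality now gives
$$\|d\|_{L^2}^2\le N^{-\epsilon}\Delta_w(y)^2+N^C\tau_{w'}[y]^2.$$

Since $X_e$ is a function of $V$, we have $\Delta_w(y)^2=\mathbb E\operatorname{Var}(X_y\mid V)+\|d\|_{L^2}^2$. This proves (6.4) at $w$, with error $N^C\tau_{w'}[y]^2$. Lemma 5.1 then gives (6.5) at $w$ with $\tau_w\le N^C(\tau_{w'}+\tau)$, where $\tau$ is the error in that lemma.

There are $O(\log N)$ steps, so all errors are at most $\mathrm e^{C(\log N)^2}\tau$. This is still negligible. ∎

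### 6.3. Proof of Proposition 4.3

Let $y$ be equivariant and $1$-Lipschitz. The matrix $y(0)$ is a scalar, and after subtracting it we have $[y]\le N$.

The function $e\mapsto\mathbb E\|R(y-e)R\|_2^2$ is strictly convex. It is invariant under $e\mapsto e^*$ and under conjugation by $\Gamma$. Its minimizer is therefore self-adjoint and commutes with $\Gamma$. By irreducibility, it is a real scalar.

By (2.1) and (5.2), $\operatorname{Var}(X_y\mid V)\lesssim|v|^2|v'|^2/N$. Moreover, $\mathbb E|v|^2|v'|^2=\mathbb Eg_2^2\gtrsim1$. So Lemma 6.2 gives (4.2), since removing the conditioning on $\Omega$ changes both sides by negligible amounts.

For (4.3), take $y=z-H$. Then $R(y-b)R=R-bR^2$ for scalar $b$. Up to a negligible error,
$$\Delta_w(y)^2=N^{-1}\big(\kappa_2-\kappa_3^2/\kappa_4\big).$$
For every $A\in\mathcal H$,
$$2|v^*Av'|\le|v'||Av|+|v||Av'|\le\|V\|_2\|AV\|_2.$$
Apply (2.1), using the second term of (5.2). Each of the $\beta$ real components of $X_y$ then has conditional variance at most $\|V\|_2^2/(4\beta N)$. Since $\mathbb E\|V\|_2^2=2\kappa_2+O(\tau)$, Lemma 6.2 gives
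$$\kappa_2-\kappa_3^2/\kappa_4\le\big(\tfrac12+o(1)\big)\kappa_2.$$
This implies (4.3). ∎

## References

[AC] A. Adhikari, Z. Che, *The edge universality of correlated matrices*, arXiv:1712.04889.

[AEKS] J. Alt, L. Erdős, T. Krüger, D. Schröder, *Correlated random matrices: band rigidity and edge universality*, Ann. Probab. 48 (2020).

[BGL] D. Bakry, I. Gentil, M. Ledoux, *Analysis and Geometry of Markov Diffusion Operators*, Springer, 2014.

[BX] Z. Bao, X. Xu, *Extreme eigenvalues of log-concave ensemble*, arXiv:2212.11634.

[BK] F. Barthe, B. Klartag, *Spectral gaps, symmetries and log-concave perturbations*, arXiv:1907.01823.

[Bo] P. Bourgade, *Extreme gaps between eigenvalues of Wigner matrices*, J. Eur. Math. Soc. 24 (2022).

[BEY] P. Bourgade, L. Erdős, H.-T. Yau, *Edge universality of beta ensembles*, Comm. Math. Phys. 332 (2014).

[BH] P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.

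[BMP] P. Bourgade, K. Mody, M. Pain, *Optimal local law and central limit theorem for β-ensembles*, Comm. Math. Phys. 390 (2022).

[BL] H. J. Brascamp, E. H. Lieb, *On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems*, J. Funct. Anal. 22 (1976).

[CW] A. Carbery, J. Wright, *Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$*, Math. Res. Lett. 8 (2001).

[Ch] S. Chatterjee, *Superconcentration and Related Topics*, Springer, 2014.

[CL] G. Chen, X. Lyu, *Tracy–Widom law for sample covariance matrices under quadratic form concentration*, arXiv:2610.41416.

[CES] G. Cipolloni, L. Erdős, D. Schröder, *Eigenstate thermalization hypothesis for Wigner matrices*, Comm. Math. Phys. 388 (2021).

[CIK] T. Claeys, A. Its, I. Krasovsky, *Higher-order analogues of the Tracy–Widom distribution and the Painlevé II hierarchy*, Comm. Pure Appl. Math. 63 (2010).

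[CE] D. Cordero-Erausquin, *On matrix-valued log-concavity and related Prékopa and Brascamp–Lieb inequalities*, Adv. Math. 351 (2019).

[DG] P. Deift, D. Gioev, *Universality at the edge of the spectrum for unitary, orthogonal, and symplectic ensembles of random matrices*, Comm. Pure Appl. Math. 60 (2007).

[El] R. Eldan, *Thin shell implies spectral gap up to polylog via a stochastic localization scheme*, Geom. Funct. Anal. 23 (2013).

[ESY] L. Erdős, B. Schlein, H.-T. Yau, *Wegner estimate and level repulsion for Wigner random matrices*, Int. Math. Res. Not. (2010).

[EYY] L. Erdős, H.-T. Yau, J. Yin, *Rigidity of eigenvalues of generalized Wigner matrices*, Adv. Math. 229 (2012).

[FG] A. Figalli, A. Guionnet, *Universality in several-matrix models via approximate transport maps*, Acta Math. 217 (2016).

[HS] B. Helffer, J. Sjöstrand, *On the correlation for Kac-like models in the convex case*, J. Stat. Phys. 74 (1994).

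[JNP] D. Jekel, E. A. Nikitopoulos, F. Parraud, *Asymptotic expansion for transport maps between laws of multimatrix models*, arXiv:2604.03213.

[JM] I. M. Johnstone, Z. Ma, *Fast approach to the Tracy–Widom law at the edge of GOE and GUE*, Ann. Appl. Probab. 22 (2012).

[KR] S. Karlin, Y. Rinott, *Classes of orderings of measures and related correlation inequalities I*, J. Multivariate Anal. 10 (1980).

[KRV] M. Krishnapur, B. Rider, B. Virág, *Universality of the stochastic Airy operator*, Comm. Pure Appl. Math. 69 (2016).

[LY] J. O. Lee, J. Yin, *A necessary and sufficient condition for edge universality of Wigner matrices*, Duke Math. J. 163 (2014).

[Pe] S. Péché, *The largest eigenvalue of small rank perturbations of Hermitian random matrices*, Probab. Theory Related Fields 134 (2006).

[SX] K. Schnelli, Y. Xu, *Convergence rate to the Tracy–Widom laws for the largest eigenvalue of Wigner matrices*, Comm. Math. Phys. 393 (2022).

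[So] A. Soshnikov, *Universality at the edge of the spectrum in Wigner random matrices*, Comm. Math. Phys. 207 (1999).
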